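\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=*,itemsep=2pt}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Diam}{{\rm Diam}}
\newcommand{\MinA}{{\rm MinA}}
\newcommand{\Area}{{\rm Area}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\sys}{{\rm sys}_{\pi_2}}

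\begin{document}
\title[Scalar curvature finiteness]{Scalar Curvature Finiteness for Three-Manifolds under the MinA Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the hypotheses of the Gromov--Sormani MinA scalar compactness conjecture bound the topology. Only finitely many closed oriented three-manifolds carry a metric with nonnegative scalar curvature, volume at most $V$, and no closed minimal surface of area less than $A$. No symmetry and no diameter bound are assumed.

More precisely, such a manifold has at most $CV/A^{3/2}$ prime summands, and the fundamental group of each spherical summand has order at most $CV^2/A^3$, where $C$ is universal. Both rates are optimal. The first bound comes from a new systolic inequality for essential two-spheres. The second combines inverse mean curvature flow with heat kernel estimates on singular Ricci flows.
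\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Compactness theorems for sectional and Ricci curvature are accompanied by finiteness theorems, such as those of Cheeger \cite{Ch} and Anderson--Cheeger \cite{AC}. For scalar curvature, Gromov \cite{Gr} and Sormani \cite{So} proposed that noncollapsing in dimension three be measured by
\begin{equation}
\MinA(M,g):=\inf\{\Area(\Sigma)\mid \Sigma\subset M\text{ is a closed embedded minimal surface}\}.
\end{equation}
We write $R$ for the scalar curvature. The manifold $M$ is always closed, connected and oriented.

\begin{conjecture}[Gromov--Sormani MinA scalar compactness conjecture]\label{conj}
Every sequence of three-manifolds with
\begin{equation}
R\ge0,\qquad \Vol\le V,\qquad \Diam\le D,\qquad \MinA\ge A>0
\end{equation}
subconverges, in the volume-preserving intrinsic flat sense, to a rectifiable geodesic space with Euclidean tangent cones and generalized nonnegative scalar curvature.
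\end{conjecture}

The conjecture has been studied in special classes. Park, Tian and Wang \cite{PTW} treated rotationally symmetric metrics, Tian and Wang \cite{TW} warped circles over the round sphere, and Allen, Tian and Wang \cite{ATW} the conformal case. C.~Wang and Z.~Wang \cite{WW} treated warped products on $\Sph^2\times\Sph^1$ with varying rotationally symmetric base, and found that the diameter bound is redundant there. Their class contains the drawstrings of Kazaras and Xu \cite{KX}, which show that the hypotheses allow distances to degenerate. Mazurowski and Yao \cite{MaY} proved that scalar curvature bounds pass to certain weak limits when the limit is smooth.

In all these works the underlying manifold is fixed in advance. Here we ask what the hypotheses say about an arbitrary three-manifold. The closest earlier result that we know is Perelman's finiteness theorem \cite[10.5]{P1}, \cite[Section 37]{KL0}. It assumes an almost Euclidean isoperimetric inequality in all balls of a definite radius, which is much stronger than a bound on $\MinA$. Our main result is the following.

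\begin{theorem}[Finiteness of diffeomorphism types]\label{thm:main}
Given $V,A>0$, only finitely many closed oriented three-manifolds, up to diffeomorphism, admit a metric with
\begin{equation}
R\ge0,\qquad \Vol\le V,\qquad \MinA\ge A.
\end{equation}
\end{theorem}

In particular, every sequence in Conjecture \ref{conj} has a subsequence of constant topology. The theorem makes no claim about convergence of the metrics. Nor does it follow formally from intrinsic flat convergence, under which topology can disappear.

By \cite{GL,P2}, a manifold with $R\ge0$ is either flat or diffeomorphic to
\begin{equation}\label{eq:prime}
\Sph^3/\Gamma_1\,\#\cdots\#\,\Sph^3/\Gamma_l\,\#\,b(\Sph^2\times\Sph^1),\qquad \Gamma_j\ne1 .
\end{equation}
So we must bound the orders $|\Gamma_j|$ and the number $n=l+b$ of prime summands.

\begin{theorem}[Orders of the spherical summands]\label{thm:order}
There is a universal constant $C$ such that, if $(M,g)$ has $R\ge0$ and $\Sph^3/\Gamma$ is a prime summand of $M$, then
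\begin{equation}
|\Gamma|\cdot\MinA(M,g)^3\le C\,\Vol(M,g)^2 .
\end{equation}
\end{theorem}

Thus every metric with $R\ge0$ on $\Sph^3/\Gamma$ has a closed embedded minimal surface of area at most $C|\Gamma|^{-1/3}\Vol^{2/3}$.

Theorem \ref{thm:order} is proved in Section \ref{sect:order}. Under Ricci flow the summand eventually becomes round. We follow the conjugate heat kernel from that moment back to the initial metric. If $|\Gamma|$ is large, the kernel is concentrated on a set of small perimeter. There are then two cases. In the first, inverse mean curvature flow encloses this set in a ball, which contradicts a Gaussian isoperimetric inequality on a finite cover. In the second, the kernel is spread over the main part of $M$, and the flow has an almost flat component of positive scalar curvature, which is impossible.

The next result needs less than the $\MinA$ condition. Let $\sys(M,g)$ be the least area of a homotopically nontrivial map $\Sph^2\to M$. By Meeks and Yau \cite{MY1}, $\sys\ge\MinA$.

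\begin{theorem}[Systolic inequality for two-spheres]\label{thm:sys}
There is a universal constant $C$ such that, if $(M,g)$ has $R\ge0$ and $M$ has $n\ge3$ prime summands, then
\begin{equation}
n\cdot\sys(M,g)^{3/2}\le C\,\Vol(M,g).
\end{equation}
\end{theorem}

Earlier work bounds $\sys$ by a positive lower bound for $R$; see Bray--Brendle--Neves \cite{BBN}, Xu \cite{Xu1}, and the examples of He and Li \cite{HL}. Theorem \ref{thm:sys} is proved in Section \ref{sect:sys}. The difficulty is to exclude many nonparallel minimal spheres stacked in a thin layer. We use harmonic functions to reduce this to a problem on a surface. Needle decomposition then reduces it to a one-dimensional form of the inequality $-u''/u\ge|\nabla\ln\varphi|^2$ on which \cite{WW} is based.

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are six closed oriented flat three-manifolds. For the manifolds \eqref{eq:prime}, Theorem \ref{thm:sys} bounds $n$ and Theorem \ref{thm:order} bounds each $|\Gamma_j|$. There are finitely many oriented spherical space forms of each order.
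\end{proof}

Several ideas are borrowed. Inverse mean curvature flow was used to estimate volume by Shi \cite{Shi} and capacity by Bray and Miao \cite{BM}; Xu \cite{Xu1,Xu2} ran it on covers and on truncated domains. Our isoperimetric estimate for the heat kernel follows the method of Bakry and Ledoux \cite{BL}. Related inequalities for smooth Ricci flows are due to Hein--Naber \cite{HN} and Bamler \cite{Ba}. Reflection of domains in scalar curvature problems goes back to Gromov and Lawson \cite{GL}. Changing the area functional to rule out a minimizing cylinder is in the spirit of \cite{CEM}.

\medskip
{\bf Organization of the paper.}
Section \ref{sect:small} studies sets of small perimeter under the $\MinA$ condition. Section \ref{sect:heat} contains the Ricci flow estimates. Theorems \ref{thm:order} and \ref{thm:sys} are proved in Sections \ref{sect:order} and \ref{sect:sys}. Section \ref{sect:examples} shows that both are sharp.

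We write $|E|$ for volume or area and $P(E)$ for perimeter. The notation $a\lesssim b$ means $a\le Cb$ with $C$ universal.

\section{Sets of small perimeter}\label{sect:small}

In this section $(M,g)$ has $R\ge0$, $\MinA\ge1$ and volume $V$. In Section \ref{sub:types} we show that a surface of small area has a well-defined small side. In Section \ref{sub:willmore} we show that the small side is topologically trivial when the Willmore energy is small.

Mean curvature $H$ is taken with respect to the outward normal. Local minimizers of $P-h|\cdot|$ have smooth boundary, and $C^{1,1}$ boundary in the presence of a smooth obstacle; see \cite[Section 1]{HI}. A set is \emph{$\pi_1$-trivial} if it lies in an open set all of whose loops are contractible in $M$.

\subsection{Basic consequences of the MinA condition}\label{sub:types}

\begin{lemma}[Small and large sets]\label{lem:types}
The sets with $P\le\frac14$ can be divided into two types, \emph{small} and \emph{large}, so that the following hold for some $\delta=\delta(g)>0$.
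\begin{enumerate}
\item The empty set is small, and $E$ is small if and only if $M\setminus E$ is large.
\item If $|E\triangle F|<\delta$, then $E$ and $F$ have the same type.
\item If $E$ is small and $P(E)+P(F)\le\frac14$, then $E\cap F$ is small and $E\cup F$ has the type of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $M$ by finitely many balls $B(x_j,r)$, with $r$ so small that geodesic spheres of radius at most $2r$ are smooth and have area less than $\frac18$. Let $E,F$ have perimeter at most $\frac14$ and $|E\triangle F|<\delta$. For small $\delta$, the coarea formula gives $r_j\in(r,2r)$ with
\[
\sum_j|\partial B(x_j,r_j)\cap(E\triangle F)|<\tfrac18 .
\]
Grow these balls one after another, replacing $E$ by $F$ inside them. This gives an $L^1$-continuous path from $E$ to $F$ with $P\le\frac34$.

A \emph{chain} is a finite sequence of sets with $P\le\frac14$ whose consecutive members are $\delta$-close. A chain from $\emptyset$ to $M$ would give a sweepout with $P\le\frac34$. Min-max theory \cite{Pi}, \cite[Section 5]{Zh} would then produce a closed embedded minimal surface of area at most $\frac34$. So there is no such chain.

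Given $E$, consider the sets reached from $E$ by chains with $P\le P(E)$. They form a compact set in $L^1$. A member of least perimeter is a local minimizer of $P$, so its boundary is a smooth minimal surface of area at most $\frac14$, and hence is empty. Thus $E$ is chained to exactly one of $\emptyset$ and $M$, without ever exceeding $P(E)$. Call $E$ small in the first case and large in the second. Items (1) and (2) are immediate. For (3), take the intersection or union of $F$ with a chain from $E$ to $\emptyset$.
\end{proof}

By (2), the small sets form a compact family, and a minimizer among small sets that has $P<\frac14$ is a local minimizer.

\begin{lemma}\label{lem:balls}
Let $E$ be a smooth small domain with $P(E)\le\frac18$. If every component of $\partial E$ is a sphere, then $E$ is $\pi_1$-trivial.
\end{lemma}

\begin{proof}
Fix $0<h<1/(8V)$ and minimize $P-h|\cdot|$ among small sets containing $E$. The minimizer has $P<\frac14$, is not $M$, and has $C^{1,1}$ boundary with $H\ge h$. Mollifying its signed distance function gives a smooth strictly mean-convex domain $U\ne M$ containing $\overline E$.

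If a component of $\partial E$ were homotopically nontrivial in $U$, then \cite{MY1,MY2} would give an embedded minimal sphere or projective plane of area at most $\frac18$. So each component of $\partial E$ bounds a ball in $U$. For each component of $E$, one of these balls contains it, since otherwise that component and the balls would fill $M$.
\end{proof}

\subsection{Domains of small Willmore energy}\label{sub:willmore}

\begin{proposition}\label{prop:imcf}
Let $E$ be a connected small domain with $C^{1,1}$ boundary, $P(E)\le\frac1{100}$, and $\int_{\partial E}H_+^2<\omega$. If $E$ is not $\pi_1$-trivial, or if $\omega>16\pi$, then $\omega V^2\gtrsim1$.
\end{proposition}

Applying this to a small geodesic ball with $\omega=17\pi$, we obtain the following.

\begin{corollary}\label{cor:vol}
$V\gtrsim1$.
\end{corollary}

\begin{proof}[Proof of Proposition \ref{prop:imcf}]
Put $b=50^{-3/2}$ and suppose that $\frac32\sqrt\omega\,V\le b$. Call $G$ \emph{good} if it is a connected small domain containing $E$, its boundary is of class $C^1\cap W^{2,2}$, and
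\begin{equation}\label{eq:good}
\int_{\partial G}H^2<\omega,\qquad P(G)^{3/2}<b+\tfrac32\sqrt\omega\,|G| .
\end{equation}
Then $P(G)<\frac1{30}$. By approximation, every good domain lies in a smooth good domain.

\medskip
{\bf Step 1: hulls.}
For a small set $G$ with $P(G)<\frac1{30}$, let $G^*$ be the largest minimizer of $P$ among small sets containing $G$. Submodularity of perimeter and Lemma \ref{lem:types} show that, for small $F$ with $P(F)<\frac1{30}$,
\begin{equation}\label{eq:hull}
P(F)\le P(F\cap G^*)\quad\Longrightarrow\quad F\subset G^* .
\end{equation}
In particular $G^*$ is monotone in $G$. If $G$ is smooth and connected, then $\partial G^*$ is minimal off $\partial G$, and $H=H_{\partial G}\ge0$ almost everywhere on the contact set. Also $G^*$ is connected, because $\MinA\ge1$. So the hull of a smooth good domain is good. So is the hull of a smooth approximation of $E$, and hence good domains exist.

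\medskip
{\bf Step 2: reduction to a local flow.}
Let $\mathcal U_r(G)$ be the $r$-neighborhood of $G$. If $G$ is smooth and good, Simon's monotonicity inequality \cite{Si} gives
\[
r^{-2}|\partial G\cap B(x,r)|+\int_{\partial G\cap B(x,r)}H^2\ge c(g)>0
\]
for $x\in\partial G$ and small $r$. So $\partial G$ is covered by $C(g,\omega)r^{-2}$ balls of radius $2r$. We may therefore fix $r>0$ with $|\mathcal U_{4r}(G)\setminus G|<\delta$ for all smooth good $G$.

Since $M$ is compact, there is a smooth good $G$ such that
\begin{equation}\label{eq:maximal}
\text{every good domain containing $G$ lies in $\mathcal U_r(G)$.}
\end{equation}
Otherwise an increasing sequence of good domains would yield infinitely many $r$-separated points.

Choose a smooth connected domain $U$ between $\mathcal U_{3r}(G)$ and $\mathcal U_{4r}(G)$. Give it a complete metric $g'\ge g$ that has conical ends and equals $g$ on $\mathcal U_{2r}(G)$. Let $u$ be the weak inverse mean curvature flow from $G$ in $(U,g')$ \cite[Theorem 3.1]{HI}. Put $G_0=G$, $G_t=\{u<t\}$ for $t>0$, and $G_t^+={\rm int}\{u\le t\}$.

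We use the following facts from \cite[Sections 1, 4, 5]{HI}. For $t>0$ the set $G_t$ is connected, has $C^1\cap W^{2,2}$ boundary of $g'$-area $e^tP_{g'}(G_0^+)$, and its complement in $U$ has no precompact component. The set $G_t^+$ is the minimizing hull of $G_t$, and $G_s\to G_t^+$ as $s\downarrow t$. Put $y(t)=\int_{\partial G_t}H^2$ for $t>0$, and $y(0)=\int_{\partial G_0^+}H^2$. While the flow stays in $\mathcal U_{2r}(G)$, where $R\ge0$, we have $y(0)<\omega$ and the Geroch inequality
\begin{equation}\label{eq:geroch}
y(s)\le y(t)+\int_t^s\Big(4\pi\chi(\partial G_\tau)-\tfrac12y(\tau)\Big)d\tau,\qquad t<s .
\end{equation}
We show that $G_t$ is good for all $t$. This is absurd, since its perimeter grows exponentially. Note that every set between $G$ and $U$ with $P\le\frac14$ is small.

\medskip
{\bf Step 3: the continuity argument.}
Suppose that $G_t$ is good. By Step 1 and \eqref{eq:maximal}, $G_t^*\subset\mathcal U_r(G)$. Hence
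\[
P(G_t^+)\le P_{g'}(G_t^+)\le P_{g'}(G_t^+\cap G_t^*)=P(G_t^+\cap G_t^*),
\]
and \eqref{eq:hull} gives $G_t^+\subset\mathcal U_r(G)$. For $s$ slightly larger than $t$, therefore, $G_s\subset\mathcal U_{2r}(G)$. Then $G_s$ is good, by \eqref{eq:geroch} and the strictness of \eqref{eq:good}.

If $t>0$, then $\partial G_t$ is connected. Indeed, each component of $M\setminus\overline{G_t}$ contains points outside $U$. A small component would lie in $G_t^*$, since adding it to $G_t^*$ does not increase perimeter. So all components are large. Two disjoint sets of such small perimeter cannot both be large, so there is only one. Each component of $\partial G_t$ separates $M$, because minimizing in a nonzero mod $2$ homology class would contradict $\MinA\ge1$. So $\partial G_t$ is connected.

Now suppose that $G_s$ is good for all $s<t$. If $E$ is not $\pi_1$-trivial, Lemma \ref{lem:balls} shows that no $\partial G_s$, $0<s<t$, is a sphere. Then $\chi\le0$ and $y(t)\le y(0)<\omega$. If instead $\omega>16\pi$, then $\chi\le2$ gives $y(t)\le\max\{y(0),16\pi\}<\omega$. By the coarea formula and H\"older's inequality,
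\[
|G_t|-|G|\ge\int_0^t\!\int_{\partial G_s}\frac1H\,ds\ge\int_0^t\frac{P(G_s)^{3/2}}{\sqrt\omega}\,ds
\ge\frac{2}{3\sqrt\omega}\big(P(G_t)^{3/2}-P(G)^{3/2}\big).
\]
Thus $G_t$ is good. This completes the proof.
\end{proof}

\section{Heat kernel estimates on singular Ricci flows}\label{sect:heat}

In this section $(M,g)$ has $R\ge0$ and a prime summand $\Sph^3/\Gamma$ of order $p>2$. We construct a probability measure on $M$ that records the size of $\Gamma$. We then prove a gap lemma, which will be applied to a time slice of the flow.

\subsection{Preliminaries on singular Ricci flows}

Let $\M$ be the singular Ricci flow of Kleiner and Lott \cite{KL1} with $\M_0=(M,g)$. It is a smooth spacetime. On each set where time and $R$ are bounded, it is the smooth limit of Perelman's flows with surgery as the surgery parameter tends to zero \cite[Theorem 4.1]{KL1}.

On each bounded time interval $R$ is proper, the volume is finite, and points of large curvature have canonical neighborhoods. Since $M$ is not flat, $R>0$ for $t>0$. Finally, the slice $\M_t$ is compact for almost every $t$, because the set of exceptional times has Minkowski dimension at most $\frac12$ \cite{KL2}.

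\begin{lemma}\label{lem:round}
There are $T>0$, $0<r\le\sqrt T/4$, a compact component $N\subset\M_T$, and a finite regular covering $\hat\M\to\M$ with the following properties. The component $N$ is $C^2$-close to a round space form of radius $r$ with fundamental group $\Gamma$. The components of $\hat\M_T$ over $N$ are simply connected.
\end{lemma}

\begin{proof}
Since $R$ becomes positive, the approximating flows with surgery are extinct by a time $T_0$ independent of the surgery parameter. In each of them a component with fundamental group $\Gamma$ is eventually discarded. As $p>2$, it is then $\epsilon$-round \cite{P2,KL0}. On a nearly round component with $|\pi_1|>2$, the only possible canonical neighborhood is the $\epsilon$-round component itself. So it remains $\epsilon$-round backward in time until its curvature falls to the canonical neighborhood threshold for $[0,T_0]$. That threshold is independent of the surgery parameter. Hence $\M$ has a nearly round component with group $\Gamma$. By Hamilton's theorem it shrinks to a round point, and we take $T$ close to its extinction time.

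The group $\pi_1(M)$ is virtually free, so $M$ has a finite regular cover with torsion-free fundamental group. This cover extends over each flow with surgery, because surgeries take place along spheres. Components of the lifted slices are connected summands of the cover, so those over a spherical component are simply connected. A compact domain has only finitely many covers with a given deck group, so a diagonal argument gives $\hat\M$.
\end{proof}

Canonical neighborhoods lift, so $\hat\M$ is again a singular Ricci flow. Write $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$. Let $k(y,z)$ be the minimal heat kernel, that is, the limit of the Dirichlet kernels of an exhaustion. It solves $\Box k=0$ in $y$ and $\Box^*k=0$ in $z$, and it satisfies the reproduction formula. Since $R\ge0$,
\begin{equation}\label{eq:submarkov}
\int_{\M_t}k(y,z)\,dy\le1 .
\end{equation}
Lai \cite[Theorem 5.5 and Corollary 5.6]{Lai} proved that $k(y,\cdot)$ has integral one on each earlier slice, and that $k(y,\cdot)R^j$ is bounded away from $y$ for every $j$. We apply this on $\hat\M$. The kernel of $\M$ is the sum over the deck group and has the same properties.

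We also use solutions of $\Box^*\rho=0$ that start from a smooth positive probability density on a compact component of a slice. Such a solution is a mixture of kernels. It is dominated by a multiple of one kernel based at a slightly later time, so it has the same decay. Put
\[
\Ent(\rho)=-\int\rho\ln\rho,\qquad \F(\rho)=\int\Big(\frac{|\nabla\rho|^2}{\rho}+R\rho\Big).
\]

\begin{lemma}[Monotonicity formulas]\label{lem:mono}
Let $\rho(t)$, $t<t_1$, be a solution of either kind that starts at time $t_1$.
\begin{enumerate}
\item If $Q$ is locally Lipschitz, has polynomial growth in $R$, and satisfies $\Box Q\le0$ weakly, then $\int Q\rho(t)$ is nonincreasing in $t$.
\item $\F(\rho(t))$ is nondecreasing and is at most $\frac{3}{2(t_1-t)}$.
\item If $\rho$ starts from a smooth density, then
\begin{equation}\label{eq:entropy}
\Ent(\rho(0))\le\Ent(\rho(t_1))+\tfrac32\ln\big(1+t_1\F(\rho(t_1))\big).
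\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Use cutoffs $\eta(R/j)$. They have compact support on bounded time intervals. By the canonical neighborhood assumption, their first time derivative and first two space derivatives grow at most polynomially in $j$. By interior estimates at the curvature scale, $\rho$ and its derivatives decay faster than any power of $R$. Since $\rho\ge0$, so do $\rho\ln\rho$ and $|\nabla\rho|^2/\rho$. Hence the error terms in integrations by parts vanish as $j\to\infty$. This gives (1).

With $\rho=e^{-f}$, the identities of \cite{P1} read
\[
\Box^*(\rho\ln\rho)=-(|\nabla f|^2+R)\rho,\qquad
\Box^*\big((2\Delta f-|\nabla f|^2+R)\rho\big)=-2|\Ric+\nabla^2f|^2\rho .
\]
Near a zero of $\rho$ we add a small positive local solution and pass to the limit. The second identity then becomes the inequality $\le$, which is all we need. Integration gives $\frac d{dt}\Ent=-\F$ and $\frac d{dt}\F\ge\frac23\F^2$. Since $\F\ge0$, items (2) and (3) follow.
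\end{proof}

\subsection{Isoperimetric inequalities for the heat kernel}

For $y\in\M_t$ let $\rho_y>0$ be the restriction of $k(y,\cdot)$ to $M=\M_0$. Put
\[
d\nu_y=\rho_y\,d\Vol,\qquad P_y(E)=\int_{\partial^*E}\rho_y,\qquad v_y=e^{\Ent(\rho_y)} .
\]
The number $v_y$ is the effective volume occupied by $\nu_y$. By Jensen's inequality, $v_y\le\Vol(M)$. By Lemma \ref{lem:mono},
\begin{equation}\label{eq:fisher}
\int_M\frac{|\nabla\rho_y|^2}{\rho_y}\le\frac3{2t},\qquad\int_M|\nabla\rho_y|\lesssim t^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:gauss}
Let $\Psi(w)=w\big(\sqrt{1+\ln(1/w)}-1\big)$. For $y\in\M_t$ and $E\subset M$ of finite perimeter,
\begin{equation}\label{eq:gauss}
\Psi(\nu_y(E))\le2\sqrt t\,P_y(E).
\end{equation}
If $|E|>0$, the function $y\mapsto\sqrt{\ln(1/\nu_y(E))}$ is $\frac1{2\sqrt t}$-Lipschitz on $\M_t$. Both statements also hold on $\hat\M$.
\end{lemma}

\begin{proof}
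Let $w(y)=\int w_0\,d\nu_y$, where $0<w_0\le1$ is smooth. The derivatives of $w$ grow polynomially in $R$. At time $\tau$ the function $\tau|\nabla w|^2/w-w\ln(1/w)$ is a subsolution, as in \cite{Zhang}. So Lemma \ref{lem:mono}(1) gives
\[
\tau|\nabla w|^2\le w^2\ln(1/w).
\]
Since $0\le-\Psi''(w)\le w^{-1}(1+\ln(1/w))^{-1/2}$, we get $\Box\Psi(w)\le|\nabla w|/\sqrt\tau$. Also $\Box|\nabla w|\le0$. Hence $\Psi(w)+2(\sqrt t-\sqrt\tau)|\nabla w|$ is a subsolution for $\tau\le t$, and
\[
\Psi(w(y))\le\int\Psi(w_0)\,d\nu_y+2\sqrt t\int|\nabla w_0|\,d\nu_y .
\]
Let $w_0$ tend strictly in $BV$ to the indicator function of $E$, and use $\Psi(0)=\Psi(1)=0$.
\end{proof}

Applying \eqref{eq:gauss} to $E$ or to its complement gives
\begin{equation}\label{eq:cheeger}
\nu_y(E)\big(1-\nu_y(E)\big)\lesssim\sqrt t\,P_y(E).
\end{equation}
By the coarea formula, this implies the $L^1$ Poincar\'e inequality for $\nu_y$ with constant $C\sqrt t$. We apply it to $\ln\rho_y$, whose mean is $-\ln v_y$, and use \eqref{eq:fisher}. The result is
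\begin{equation}\label{eq:conc}
\int_M|\ln(v_y\rho_y)|\,d\nu_y\lesssim1 .
\end{equation}

\begin{proposition}\label{prop:point}
There is a point $x\in\M_T$ with $v_x\lesssim T^{3/2}/p$ such that, for every $\pi_1$-trivial set $E\subset M$ of finite perimeter,
\begin{equation}\label{eq:logp}
\nu_x(E)\big(\sqrt{\ln p}-2\big)\le2\sqrt T\,P_x(E).
\end{equation}
\end{proposition}

\begin{proof}
Start from the uniform probability density on $N$. Since $|N|\lesssim r^3/p$ and $\F\lesssim r^{-2}$, \eqref{eq:entropy} bounds the entropy at time $0$ by $\ln(T^{3/2}/p)+C$. Entropy is concave, so some $x\in N$ satisfies the same bound.

Lift $x$ to $\hat x$ in a component $\hat N$ over $N$. Then $\Diam(\hat N)\le\sqrt T$, and the stabilizer of $\hat N$ in the deck group is $\Gamma$. The preimage of $E$ is a disjoint union of sheets that are permuted freely. For a sheet $F$ we have
\[
\sum_{\gamma\in\Gamma}\nu_{\gamma\hat x}(F)=\sum_{\gamma\in\Gamma}\nu_{\hat x}(\gamma^{-1}F)\le1,
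\]
so $\nu_{\gamma\hat x}(F)\le1/p$ for some $\gamma$. The Lipschitz estimate in Lemma \ref{lem:gauss} gives $\sqrt{\ln(1/\nu_{\hat x}(F))}\ge\sqrt{\ln p}-\frac12$. Now apply \eqref{eq:gauss} to $F$ and sum over the sheets.
\end{proof}

\subsection{A gap lemma}

We use the integral pinching theorem of Dai, Petersen and Wei \cite{DPW}; see also \cite{CWY}. It states that a closed three-manifold with diameter at most $D$, on which the average of $|\Rm|^2$ is at most $\epsilon(D)$, is an infranilmanifold. The point of the next lemma is that its constant does not depend on $v$.

\begin{lemma}\label{lem:gap}
For every $C_0$ there is $\epsilon>0$ with the following property. Let $X$ be a closed connected three-manifold with $R\ge0$, and let $\mu=\Vol/v$ for some $v>0$. Assume that $\mu(X)\le C_0$ and that, for all Lipschitz $\phi$,
\begin{equation}\label{eq:FK}
\int\phi^2d\mu\le C_0\,\mu(\{\phi\ne0\})^{2/3}\int\big(|\nabla\phi|^2+(R+1)\phi^2\big)d\mu .
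\end{equation}
Let $e^{-f/2}$ be the first eigenfunction of $-4\Delta+R$, with eigenvalue $\lambda$ and $\int e^{-f}d\mu=1$. If
\[
\lambda\le\epsilon\qquad\text{and}\qquad\int|\Ric+\nabla^2f|^2e^{-f}d\mu\le\epsilon,
\]
then $X$ is an infranilmanifold.
\end{lemma}

\begin{proof}
Constants in this proof depend on $C_0$. We first claim the following. If a Lipschitz function $\psi$ has a zero, and the band $B=\{|\psi|<1\}$ satisfies $\int_B(R^2+|\nabla\psi|^4)d\mu\le1$, then $\mu(B)\ge c_0>0$.

Let $\mu_j=\mu(\{|\psi|<2^{-j}\})$, and assume $\mu_0\le1$. Applying \eqref{eq:FK} to a cutoff function of $\psi$ and using the Cauchy--Schwarz inequality, we get
\[
\mu_{j+1}\le C4^j\mu_j^{2/3+1/2}.
\]
If $\mu_0$ is small, then $\mu_j$ decays faster than any geometric sequence. But $\{|\psi|<2^{-j}\}$ contains a ball of radius $c(\psi)2^{-j}$. This proves the claim.

Put $S=\Ric+\nabla^2f$. The eigenvalue equation is $2\Delta f-|\nabla f|^2+R=\lambda$, so $R+|\nabla f|^2=2\,{\rm tr}\,S-\lambda$. Since $R\ge0$,
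\[
\int(R^2+|\nabla f|^4)e^{-f}d\mu\le C\epsilon .
\]
We have $\min f\le\ln C_0$. Fix an integer $J>C_0/c_0$ and put $c_j=\ln C_0+2j$. If $\max f\ge c_J$ and $\epsilon$ is small, then the claim applies to $f-c_j$ for $1\le j\le J$. This gives $J$ disjoint bands of total measure greater than $C_0$. So $f\le C$, and
\[
\int\big(R^2+|\nabla f|^4+|S|^2\big)d\mu\le C\epsilon .
\]
Bochner's formula and $\Delta f={\rm tr}\,S-R$ give, with norms in $L^2(\mu)$,
\[
\|\nabla^2f\|^2=\|\Delta f\|^2-\int\Ric(\nabla f,\nabla f)\,d\mu\le C\epsilon+C\sqrt\epsilon\,\|\Ric\| .
\]
Since $\|\Ric\|\le\|S\|+\|\nabla^2f\|$, we obtain $\|\Ric\|^2\le C\epsilon$. In dimension three this gives $\|\Rm\|^2\le C\epsilon$.

Finally, apply the claim to translates of a distance function. Every nonempty band around a level has measure at least $\min\{c_0,\frac12\}$. So $\mu(X)\ge c$ and $\Diam(X)\le C$, and \cite{DPW} applies.
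\end{proof}

\section{Uniform bound for the orders of the summands}\label{sect:order}

We now combine Sections \ref{sect:small} and \ref{sect:heat}. The proof splits into two cases, according to the type of the set that carries $\nu_x$.

\begin{proof}[Proof of Theorem \ref{thm:order}]
Scale so that $\MinA=1$. Suppose that $p/V^2\to\infty$ along a sequence of manifolds, whose index we suppress. By Corollary \ref{cor:vol}, $p\to\infty$. Take $x$ and $T$ from Proposition \ref{prop:point}, and write $\rho,\nu,v$ for $\rho_x,\nu_x,v_x$. Since $v\le V$ and $v\lesssim T^{3/2}/p$,
\begin{equation}\label{eq:limits}
\frac{v}{\sqrt T}\lesssim\Big(\frac{V^2}{p}\Big)^{1/3}\to0,\qquad\frac{V^2v}{T^{3/2}}\to0 .
\end{equation}

\medskip
{\bf Step 1: the set that carries $\nu$.}
We first claim that
\begin{equation}\label{eq:trivial}
E\text{ $\pi_1$-trivial and }P(E)=O(v/\sqrt T)\quad\Longrightarrow\quad\nu(E)\to0 .
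\end{equation}
Fix $\Lambda>1$. By \eqref{eq:fisher} and the coarea formula, some $\ell\in[\Lambda/v,2\Lambda/v]$ has $P(\{\rho<\ell\})\lesssim v/\sqrt T$. Then $E'=E\cap\{\rho<\ell\}$ has $P_x(E')=O(T^{-1/2})$, so $\nu(E')\to0$ by \eqref{eq:logp}. By \eqref{eq:conc}, $\nu(\{\rho\ge\ell\})\lesssim1/\ln\Lambda$. Letting $\Lambda\to\infty$ proves the claim.

By \eqref{eq:conc} there is a universal $\Lambda_0$ with $\nu(\{\Lambda_0^{-1}<v\rho<\Lambda_0\})\ge0.9$. Choose a regular value $\ell\in[\frac1{2\Lambda_0v},\frac1{\Lambda_0v}]$ of $\rho$ so that $\Omega=\{\rho>\ell\}$ satisfies
\begin{equation}
P(\Omega)\lesssim v/\sqrt T,\qquad|\Omega|\lesssim v .
\end{equation}
By \eqref{eq:limits}, $\Omega$ is eventually small or large. Let $L$ be a large universal constant, fixed below, and put $h=L/\sqrt T$. Implied constants will not depend on $L$, and limits are taken with $L$ fixed.

\medskip
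{\bf Step 2: $\Omega$ is not small.}
Suppose that it is. Let $E$ minimize $P-h|\cdot|$ among subsets of $\Omega$. Then
\[
P(E)+h|\Omega\setminus E|\le P(\Omega).
\]
So $|\Omega\setminus E|\lesssim v/L$, and $\nu(E)\ge\frac12$ for large $L$. The boundary of $E$ is $C^{1,1}$ with $H\le h$. Hence, by \eqref{eq:limits},
\[
V^2\int_{\partial E}H_+^2\le V^2h^2P(\Omega)\to0 .
\]
The components of $E$ are small, so Proposition \ref{prop:imcf} shows that $E$ is $\pi_1$-trivial. This contradicts \eqref{eq:trivial}. Thus $M\setminus\Omega$ is small.

\medskip
{\bf Step 3: a Poincar\'e inequality on the main part of $M$.}
Let $W$ minimize $P-h|\cdot|$ among small sets. Comparison with $M\setminus\Omega$ gives
\begin{equation}\label{eq:W}
P(W)+h|M\setminus(\Omega\cup W)|\le P(\Omega)+h|W\cap\Omega|\lesssim Lv/\sqrt T\to0 .
\end{equation}
So $W$ is a local minimizer, and $\partial W$ is smooth and stable with $H=h$. Test stability on a component $\Sigma$ with the constant function. The Gauss equation gives $4\pi\chi(\Sigma)\ge\int_\Sigma(R+h^2)>0$, so $\Sigma$ is a sphere.

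By Lemma \ref{lem:balls} and \eqref{eq:trivial}, $\nu(W)\to0$. Hence $|W\cap\Omega|=o(v)$. Put $Z=M\setminus\overline W$. From \eqref{eq:W} and the choice of $\Lambda_0$, we eventually have
\begin{equation}\label{eq:Z}
P(W)\lesssim v/\sqrt T,\qquad v\lesssim|Z|\lesssim v .
\end{equation}

Let $\beta$ be the sum of the area measure on $\partial W$ and $h$ times the volume measure on $Z$. Then $\beta(M)\to0$. We claim that every smooth domain $E$ transverse to $\partial W$ satisfies
\begin{equation}\label{eq:beta}
\min\{\beta(E),\beta(M\setminus E)\}\le|\partial E\cap Z| .
\end{equation}
This is clear if $|\partial E\cap Z|\ge\frac1{16}$. Otherwise $E\cup W$ and $(M\setminus E)\cup W$ have perimeter less than $\frac18$. They are not both large, since the union of their complements is the large set $Z$. Comparing $W$ with the one that is small gives \eqref{eq:beta}.

Let $u$ be smooth and let $b$ be its $\beta$-median. Applying \eqref{eq:beta} and the coarea formula to $(u-b)_\pm^2$ gives $\int(u-b)^2d\beta\le2\int_Z|u-b||\nabla u|$. By the Cauchy--Schwarz inequality,
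\begin{equation}\label{eq:poinc}
\int_{\partial W}(u-b)^2+h\int_Z(u-b)^2\le\frac4h\int_Z|\nabla u|^2 .
\end{equation}

\medskip
{\bf Step 4: all heat kernels on part of the flow are spread out.}
Put $s=T/L$ and $w(y)=\nu_y(W)$. For $y\in\M_t$ with $s\le t\le2s$, apply \eqref{eq:poinc} to $u=\sqrt{\rho_y}$. By \eqref{eq:fisher},
\begin{equation}\label{eq:spread}
\int_{\partial W}(u-b)^2\lesssim\frac1{\sqrt T},\qquad\int_Z(u-b)^2\lesssim\frac1L .
\end{equation}
In particular $b^2\lesssim1/v$. Then \eqref{eq:Z} gives $P_y(W)\lesssim T^{-1/2}$, and \eqref{eq:cheeger} gives $w(1-w)\lesssim L^{-1/2}$. For large $L$, therefore, $w\ne\frac12$ on $\M_{[s,2s]}$. So
\[
\N=\{w<\tfrac12\}\cap\M_{[s,2s]}
\]
is open and closed in $\M_{[s,2s]}$. By \eqref{eq:submarkov},
\begin{equation}\label{eq:volN}
|\N_t|\le2\int_{\M_t}(1-w)\le2|Z|\lesssim v .
\end{equation}

Let $y\in\N$. Then $\nu_y(Z)>\frac12$, while $\nu_y(Z\cap\{u>2b\})\lesssim1/L$ by \eqref{eq:spread}. So $\rho_y\lesssim1/v$ on a set of $\nu_y$-measure at least $\frac14$. By \eqref{eq:conc}, $v_y\gtrsim v$.

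Let $X$ be a compact component of $\N_t$, and let $\phi^2$ be a smooth positive probability density on $X$. The conjugate heat solution starting from $\phi^2$ is, at time $0$, a mixture of the densities $\rho_y$ with $y\in X$. So its entropy there is at least $\ln v-C$. By \eqref{eq:entropy},
\[
\ln v-C\le\Ent(\phi^2)+\tfrac32\ln\Big(1+2s\int_X(4|\nabla\phi|^2+R\phi^2)\Big).
\]
This extends by approximation to Lipschitz $\phi$ with $\int\phi^2=1$. Moreover, $\Ent(\phi^2)\le\ln|\{\phi\ne0\}|$ by Jensen's inequality. Rescale the metric of $X$ by $1/s$, and $v$ accordingly. Then \eqref{eq:FK} and $\mu(X)\le C_0$ hold with a universal $C_0$.

\medskip
{\bf Step 5: an almost flat component.}
For the almost every $t\in[s,2s]$ at which $\M_t$ is compact, let $\lambda(t)\ge0$ be the first eigenvalue of $-4\Delta+R$ on $\N_t$. Since
\[
\int_{\M_t}w\,k(x,\cdot)=\nu(W)\to0,
\]
the kernel $k(x,\cdot)$ has mass at least $\frac12$ on $\N_t$. Using its square root as a test function, we get $\lambda(t)\lesssim1/T$ from Lemma \ref{lem:mono}(2).

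The function $\lambda$ is nondecreasing. To see this, start a conjugate heat solution from the square of a first eigenfunction on one component. It stays in $\N$, by Lemma \ref{lem:mono}(1), and its $\F$-functional is monotone.

Hence there is $t\in(s,2s)$ at which $\lambda$ is differentiable and $\lambda'(t)\lesssim1/(sT)$. Let $X$ be a component of $\N_t$ that attains $\lambda(t)$. It evolves smoothly for nearby times, and its first eigenvalue touches $\lambda$ from above at time $t$. Perelman's formula \cite{P1} gives
\[
2\int_X|\Ric+\nabla^2f|^2e^{-f}=\lambda'(t),
\]
where $e^{-f/2}$ is the normalized first eigenfunction. After rescaling by $1/s$, both quantities in Lemma \ref{lem:gap} are at most $C/L$. For $L$ large, $X$ is therefore an infranilmanifold. But $R>0$ on $X$, which is impossible by \cite{GL}.
\end{proof}

\section{Uniform bound for the number of summands}\label{sect:sys}

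This section proves Theorem \ref{thm:sys} and is independent of the previous three. We begin with a lemma on surfaces. We then cut a finite cover of $M$ along minimal spheres, and show that each sphere accounts for a definite amount of volume.

\subsection{A lemma on surfaces}

\begin{lemma}\label{lem:surface}
Let $S$ be a closed connected surface with Gauss curvature $K$. Let $q$ be a smooth function such that
\begin{equation}\label{eq:spec}
\int_S\big(\tfrac43|\nabla\zeta|^2+K\zeta^2\big)\ge\int_S|\nabla q|^2\zeta^2\qquad\text{for all }\zeta .
\end{equation}
Put $Z_0=\{q\le\frac13\}$, $Z_1=\{q\ge\frac23\}$ and $Z=S\setminus(Z_0\cup Z_1)$. Then
\[
|Z|\ge\tfrac1{81}\min\{|Z_0|,|Z_1|\}.
\]
\end{lemma}

\begin{proof}
Assume $0<|Z_0|\le|Z_1|$; the other case is symmetric. Put $\beta=\frac43$, and let $e^u$ be the first eigenfunction of $-\beta\Delta+K-|\nabla q|^2$. The conformal metric $\tilde g=e^{2\beta u}g_S$ satisfies
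\[
\tilde K\ge\beta|\nabla u|_{\tilde g}^2+|\nabla q|_{\tilde g}^2 .
\]
Apply Klartag's needle decomposition \cite[Theorems 1.2 and 1.5]{Kl} to $\tilde g$ and the mean-zero function $(1_{Z_0}/|Z_0|-1_{Z_1}/|Z_1|)e^{-2\beta u}$. It disintegrates the $\tilde g$-area, outside a set where this function vanishes, into measures $J(s)\,ds$ on geodesic segments. The function has zero integral on almost every segment. Each $J$ is smooth and positive, with $J''+\tilde KJ\le0$; this pointwise inequality is the $N$-curvature needle property proved in \cite[Section 3]{Kl}.

On a segment put $\varrho=Je^{-2\beta u}$, which is the density of the original area. Let $\sigma=\int\varrho\,ds\in(0,\ell)$ be the new parameter, and let $y=J'/(J\varrho)$. From $-J''/J\ge\beta u'^2+q'^2$ and $2\beta u'J'/J-\beta u'^2\le\beta(J'/J)^2$ we obtain
\[
\frac{dy}{d\sigma}\le-\frac23y^2-\Big(\frac{dq}{d\sigma}\Big)^2 .
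\]
So $|y|\le3/(2\tau)$ on $[\tau,\ell-\tau]$, and $\int_\tau^{\ell-\tau}(dq/d\sigma)^2d\sigma\le3/\tau$.

Let $z_0\le z_1$ and $z$ be the $\sigma$-measures of $Z_0$, $Z_1$ and $Z$ on the segment. If $z_0>0$, take $\tau=z_0/3$. Both $Z_0$ and $Z_1$ meet $[\tau,\ell-\tau]$, so the Cauchy--Schwarz inequality gives $\frac19\le3z/\tau$. Thus $z\ge z_0/81$. Now integrate over the segments.
\end{proof}

\subsection{Cutting and reflecting}

Let $(M,g)$ be as in Theorem \ref{thm:sys}. After running Ricci flow for a short time we may assume $R>0$. Scale so that $\sys=1$. Stable two-sided minimal surfaces in $M$ and its covers are spheres of bounded area. Their intrinsic diameter is at most some $D=D(g)$ \cite{SY}.

The group $\pi_1(M)$ is virtually free and residually finite. So there is a cover $\hat M$ of finite degree $d$, with free fundamental group, in which all loops of length at most $D+2$ are contractible. Then $\hat M=\#_k(\Sph^2\times\Sph^1)$, and the Euler characteristic of the fundamental group gives
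\[
k-1=d\Big(b-1+\sum_j\big(1-|\Gamma_j|^{-1}\big)\Big)\ge d\Big(\frac n2-1\Big)\ge\frac{dn}6 .
\]
It therefore suffices to prove that $\Vol(\hat M)\gtrsim k$.

By repeatedly minimizing area in homology and cutting, we find $k$ disjoint stable minimal spheres in $\hat M$ with connected complement. Stable minimal spheres form a compact family, and $\hat M$ contains no projective plane. So we may choose such a system of least total area. Cutting along it gives a simply connected manifold $N$ with minimal boundary spheres $\Sigma_1,\dots,\Sigma_m$, where $m=2k\ge4$. Let $a_i=|\Sigma_i|\ge1$, and let $\Sigma_{i'}$ be the sphere glued to $\Sigma_i$.

Cycles are taken mod $2$. A cycle \emph{separates} $\Sigma_i$ from $\Sigma_j$ if its class has odd intersection with an arc joining them. The following hold.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item A cycle in $N$ that separates $\Sigma_i$ from $\Sigma_{i'}$ has area at least $a_i$.
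\item A homologically nontrivial cycle in $N$ has area at least $1$.
\item The distance in $N$ between $\Sigma_i$ and $\Sigma_{i'}$ is greater than $2$.
\end{enumerate}
To see (A) and (B), minimize area in the class of the cycle. The components of the minimizer are boundary spheres or interior stable minimal spheres. In case (A), one of them separates $\Sigma_i$ from $\Sigma_{i'}$ and can replace the $i$-th sphere of the system. In case (B), one of them is nontrivial in $N$, and hence in the universal cover of $\hat M$. For (C), a short arc could be closed up along $\Sigma_i$ to a noncontractible loop of length at most $D+2$.

By B\"ar and Hanke \cite{BH}, there is an arbitrarily $C^0$-small change of the metric of $N$ that keeps $R>0$, keeps the boundary metric, and makes the double smooth. We make this change. Then (C) still holds, and (A) and (B) hold up to an additive error $\epsilon$. We may take $m\epsilon$ as small as we wish.

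Let $Y$ be the manifold obtained by repeatedly reflecting $N$ in all its boundary spheres. It is a tree of copies of $N$, called \emph{chambers}, glued along \emph{mirrors}. It is complete and simply connected, with $R>0$. Let $r_i$ be the reflection in $\Sigma_i$, let $B_i$ be the half-space behind $\Sigma_i$, and let $\pi:Y\to N$ be the folding map. The reflections generate a nonamenable group that acts cocompactly. So $Y$ has bounded geometry and positive Cheeger constant.

\begin{lemma}\label{lem:cuts}
A closed surface $S=\partial E$ in $Y$, with $E$ and $Y\setminus E$ both unbounded, has area at least $\frac12$.
\end{lemma}

\begin{proof}
We may assume that $S$ is transverse to the mirrors. Let $\Sigma$ be a mirror with $\pi(\Sigma)=\Sigma_l$, and let $B$ be either half-space that it bounds. The compact cycles $\partial(B\cap E)$ and $\partial(B\setminus E)$ add up to $\Sigma$. So one of them folds to a cycle separating $\Sigma_l$ from $\Sigma_{l'}$. By (A),
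\[
\min\{|\Sigma\cap E|,|\Sigma\setminus E|\}\le|S\cap B|+\epsilon .
\]
Label each mirror according to whether at least half of it lies in $E$. Both labels occur far away, so some chamber $N'$ has mirrors with both labels. Add $\partial(E\cap N')$ to the sum of those mirrors of $N'$ that lie at least half in $E$. This gives a nontrivial cycle in $N'$. The half-spaces behind the mirrors of $N'$ are disjoint, so its area is at most $|S|+m\epsilon$. Now use (B).
\end{proof}

Let $f_i$ be the harmonic function on $Y$ that tends to $1$ at infinity in $B_i$ and to $0$ at infinity elsewhere. It equals half the capacitary potential of $\Sigma_i$ outside $B_i$, and $f_i\circ r_i=1-f_i$. By the maximum principle,
\begin{equation}\label{eq:fi}
\sum_if_i=1,\qquad f_i|_{\Sigma_i}=\tfrac12,\qquad f_l\circ r_j\le f_l\ \text{ on }Y\setminus B_j\quad(l\ne j).
\end{equation}
Induction on word length then gives
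\begin{equation}\label{eq:reflect}
f_l(\gamma x)\le f_l(x)\qquad\text{for }x\in N,\ \gamma\in\langle r_i,r_j\rangle,\ l\notin\{i,j\}.
\end{equation}

\begin{lemma}[Energy estimate]\label{lem:energy}
For every $i$,
\[
\int_{\{1/3<f_i<2/3\}}\sum_j|\nabla f_j|^2\lesssim a_i .
\]
\end{lemma}

\begin{proof}
Let $E_0$ be a thin tubular neighborhood of the totally geodesic sphere $\Sigma_i$, with $P(E_0)\le3a_i$ and $\int_{\partial E_0}H^2\le1$. By Xu \cite{Xu2}, a proper weak inverse mean curvature flow $u$ from $E_0$ exists whenever the isoperimetric profile tends to infinity and its reciprocal is integrable at $0$. This holds on $Y$.

The sets $E_t=\{u<t\}$ are connected, and their complementary components are unbounded. Since $Y$ is simply connected and $\Sigma_i\subset E_t$, each component of $\partial E_t$ has two unbounded sides. By Lemma \ref{lem:cuts}, $\chi(\partial E_t)\le4P(E_t)\lesssim a_i$ for $t\le1$. So \eqref{eq:geroch} gives $\int_{\partial E_t}H^2\lesssim a_i$ for $t\le1$. The function $\zeta=\min\{1,(1-u)_+\}$ has compact support, equals $1$ on $\Sigma_i$, and satisfies
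\[
\int_Y|\nabla\zeta|^2=\int_0^1\!\int_{\partial E_t}H\,dt\lesssim a_i .
\]
Hence $\int_Y|\nabla f_i|^2\lesssim a_i$. Now apply the Caccioppoli inequality to each $f_j$, with a cutoff function of $f_i$ supported in the compact set $\{\frac16\le f_i\le\frac56\}$. Sum over $j$ and use $\sum_jf_j^2\le1$.
\end{proof}

\subsection{Volume near a boundary sphere}

\begin{proposition}\label{prop:collar}
If $m\epsilon$ is below a universal constant, then $|N\cap\{f_i>\frac13\}|\gtrsim a_i$ for every $i$.
\end{proposition}

\begin{proof}
Write $a=a_i$ and $U=N\cap\{f_i>\frac13\}$. Suppose that $|U|=o(a)$ and $m\epsilon\to0$ along a sequence of examples. By Lemma \ref{lem:energy},
\begin{equation}\label{eq:thin}
\int_U\Big(1+\big(\textstyle\sum_j|\nabla f_j|^2\big)^{1/2}\Big)=o(a).
\end{equation}

\medskip
{\bf Step 1: $\Sigma_i$ faces several other spheres across thin layers.}
Let $\eta\to0$ slowly. For $s\in(\frac12-2\eta,\frac12-\eta)$ and $r\in(\frac12,1)$, define
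\begin{gather*}
U_*=\{x\in N\mid f_i(x)>s,\ d(x,\Sigma_i)<r\},\\
U_j=U_*\cap\{f_j>s\}\quad(j\ne i,i'),\qquad U_0=U_*\setminus\textstyle\bigcup_jU_j .
\end{gather*}
These sets $U_0$ and $U_j$ are disjoint and cover $\Sigma_i$. By \eqref{eq:fi} and (C), $U_j$ meets $\partial N$ only in $\Sigma_i\cup\Sigma_j$, and $U_0$ meets $\partial N$ only in $\Sigma_i$.

Let $e_0$ and $e_j$ be their perimeters in the interior of $N$. At each point of $U$, at most one $f_j$ with $j\ne i$ exceeds $\frac13$. So by \eqref{eq:thin} and the coarea formula, we can choose $s$ and $r$ with
\[
e_0+\sum_je_j=o(a).
\]

Put $D_j=U_j\cap\Sigma_i$ and $D_j'=U_j\cap\Sigma_j$. Applying (A) to the cycle $\Sigma_i+\partial U_0$ gives $|U_0\cap\Sigma_i|\le e_0+\epsilon$. Hence $\sum_j|D_j|=a-o(a)$. Next apply (A) to $\Sigma_i+\partial U_j$, and also to $\Sigma_i+\Sigma_j+\partial U_j$, which separates $\Sigma_j$ from $\Sigma_{j'}$. We get
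\[
|D_j|\le|D_j'|+e_j+\epsilon,\qquad|D_j|+|D_j'|\le a+e_j+\epsilon .
\]
Thus $|D_j|\le\frac a2+o(a)$ for every $j$. So the indices other than $i$ can be divided into two classes $I$ and $J$ such that
\begin{equation}\label{eq:split}
\sum_{j\in I}|D_j|\ge\frac a5,\qquad\sum_{j\in J}|D_j|\ge\frac a5,
\end{equation}
where $U_{i'}$ and $D_{i'}$ are understood to be empty.

\medskip
{\bf Step 2: a harmonic function that distinguishes the layers.}
Let
\[
q=\sum_{l\in I}(f_l+f_l\circ r_i),\qquad\text{so that}\qquad1-q=\sum_{l\in J}(f_l+f_l\circ r_i).
\]
Let $T_j=\bigcup_{\gamma\in\langle r_i,r_j\rangle}\gamma U_j$. These sets are disjoint, and $T_j\cap\Sigma_i=D_j$. On $U_j$ we have $\sum_{l\ne i,j}f_l\le4\eta$. By \eqref{eq:reflect},
\begin{equation}\label{eq:q}
q\ge1-8\eta\ \text{ on }T_j\ \ (j\in I),\qquad q\le8\eta\ \text{ on }T_j\ \ (j\in J).
\end{equation}
The weight $\varphi=1+q(1-q)$ satisfies
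\[
1\le\varphi\le2,\qquad-\Delta\varphi=2|\nabla q|^2,\qquad\int_{\Sigma_i}\varphi=a+o(a).
\]

\medskip
{\bf Step 3: a weighted minimal surface.}
Minimize $\int_S\varphi$ among cycles $S=\Sigma_i+\partial E$, where $E$ lies in a very large smooth bounded domain. Then $|S|\le a+o(a)$. Some component $S_0$ of $S$ folds to a cycle separating $\Sigma_i$ from $\Sigma_{i'}$. By (A), $|S_0|\ge a-\epsilon$, and so $|S\setminus S_0|=o(a)$.

Let $E_j\subset U_j$ be the mod $2$ pushforward of $E\cap T_j$ under $\pi$. The set $T_j$ is symmetric across every mirror that it meets. So its boundary consists only of copies of the interior boundary of $U_j$. Hence $\partial E_j$ is the sum of $D_j$, $\pi(S\cap T_j)$, and a mod $2$ chain supported in that interior boundary. The last chain has area at most $e_j$. Applying (A) to $\Sigma_i+\partial E_j$ gives
\[
|S\cap T_j|\ge|D_j|-e_j-\epsilon .
\]
Together with \eqref{eq:split} and \eqref{eq:q}, this yields
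\begin{equation}\label{eq:gapq}
|S_0\cap\{q\le\tfrac13\}|\ge\frac a6,\quad|S_0\cap\{q\ge\tfrac23\}|\ge\frac a6,\quad|S_0\cap\{\tfrac13<q<\tfrac23\}|=o(a).
\end{equation}

Since $S_0$ is connected and meets two different sets $T_j$, it meets $N\cup r_iN$. The monotonicity formula bounds its distance from these chambers, independently of the large domain. So $S_0$ avoids the boundary of that domain, and is a smooth two-sided stable critical point of $\int\varphi$.

Equivalently, $S_0\times\Sph^1$ is stable under invariant variations in the warped product $g_Y+\varphi^2d\xi^2$, whose scalar curvature is $R-2\Delta\varphi/\varphi$. Use the normal speed $\zeta\varphi^{-1/2}$ and the Gauss equation, and integrate by parts. With $\psi=\ln\varphi|_{S_0}$ we get
\[
\int_{S_0}\Big(|\nabla\zeta|^2+\zeta\langle\nabla\zeta,\nabla\psi\rangle-\tfrac34\zeta^2|\nabla\psi|^2+K\zeta^2\Big)
\ge\int_{S_0}\Big(\frac R2-\frac{\Delta_Y\varphi}{\varphi}\Big)\zeta^2 .
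\]
The first three terms add up to at most $\frac43|\nabla\zeta|^2$, and $-\Delta_Y\varphi/\varphi\ge|\nabla q|^2$. So \eqref{eq:spec} holds on $S_0$, and Lemma \ref{lem:surface} contradicts \eqref{eq:gapq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sys}]
Since $\sum_if_i=1$, each point of $N$ lies in at most two of the sets $\{f_i>\frac13\}$. By Proposition \ref{prop:collar},
\[
d\,\Vol(M)=\Vol(\hat M)\gtrsim\sum_ia_i\ge2k\gtrsim dn .\qedhere
\]
\end{proof}

Together with Corollary \ref{cor:vol}, this gives $n\lesssim\Vol/\MinA^{3/2}$ for every $n$.

\section{Examples and sharpness}\label{sect:examples}

The first two examples show that the rates in Theorems \ref{thm:order} and \ref{thm:sys} cannot be improved. The third shows that the sign of the scalar curvature bound matters.

\begin{example}[Round space forms]
Let $\Sph^3/\Gamma$ be round of radius one, with $|\Gamma|=p$. Its volume is $2\pi^2/p$. The preimage of a closed minimal surface has area at least $4\pi$, so $\MinA\ge4\pi/p$. Hence $\Vol^2/\MinA^3\le\pi p/16$. Thus Theorem \ref{thm:order} is sharp up to the constant for every $\Gamma$.
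\end{example}

\begin{example}[Covers of a connected sum]
Fix a metric with $R>0$ on $\#_2(\Sph^2\times\Sph^1)$. A connected cover of degree $d$ has $d+1$ prime summands and volume proportional to $d$. Its $\pi_2$-systole is independent of $d$. By the monotonicity formula, its $\MinA$ is bounded below independently of $d$. So the linear dependence in Theorem \ref{thm:sys} is optimal, also with $\MinA$ in place of $\sys$.
\end{example}

\begin{example}[Hyperbolic Dehn fillings]
There are infinitely many closed hyperbolic three-manifolds of bounded volume. A Margulis tube is foliated by mean-convex tori, so every closed minimal surface meets the thick part and has area at least a universal constant. Thus Theorem \ref{thm:main} fails if $R\ge0$ is replaced by $R\ge-6$.
\end{example}

Finally, neither the volume bound nor the $\MinA$ bound can be dropped from Theorem \ref{thm:main}. Every manifold in \eqref{eq:prime} carries a metric with $R>0$, and scaling arranges either bound alone.

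\end{document}
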